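\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{question}{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title[Almost matricial algebras and boundedly acyclic groups]{Almost matricial algebras and residually finite boundedly acyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is boundedly acyclic if its real bounded cohomology vanishes in all positive degrees. The known finitely presented non-amenable examples rely on displacement arguments that conflict with residual finiteness, while for arithmetic groups vanishing is known only in a range determined by the rank. We construct an infinite, finitely presented, residually finite group with property (T) all of whose finite-index subgroups are boundedly acyclic. We also embed every countable residually finite group into a residually finite boundedly acyclic group with property (T). Both results come from a vanishing theorem for the unit groups of algebras that agree with finite algebras away from small idempotents.
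\end{abstract}

\maketitle

\section{Introduction}

The bounded cohomology $H^*_b(G;\R)$ of a group $G$ is the cohomology of its complex of bounded real cochains. It originates in work of Johnson \cite{Jo} and was developed by Gromov in his study of the volume of manifolds \cite{Gr}. One calls $G$ \emph{boundedly acyclic} if $H^k_b(G;\R)=0$ for all $k\geq 1$.

Amenable groups are boundedly acyclic. The first non-amenable example, the group of compactly supported homeomorphisms of $\R^n$, was found by Matsumoto and Morita in 1985 \cite{MM}. Countable examples are due to L\"oh \cite{Lo17}, and finitely presented ones to Fournier-Facio, L\"oh, and Moraschini \cite{FFLM}. Further examples include all wreath products $G\wr\Z$ and Thompson's group $F$ \cite{Mo22}, Thompson's group $V$ \cite{An}, and the stable general linear group of any ring \cite{CFFLM}. The Brin--Thompson groups are boundedly acyclic too \cite{WWZZ}, so the recent discovery of Kazhdan groups among them \cite{FSS} provides infinite simple examples with property (T).

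All of these proofs rest on some form of displacement, in which subgroups are moved so as to commute with themselves (see \cite{CFFLM2} for a comparison of the methods). Displacement is at odds with having many finite quotients. For instance, if every finitely generated subgroup of $G$ commutes with one of its conjugates, then every finite quotient of $G$ is abelian.

The conflict can be evaded if one only asks for finite generation. The wreath product of a free group of rank two by $\Z$ is a limit of finite marked groups. It is therefore a quotient of a finitely generated residually finite group by a locally finite normal subgroup, and such a kernel does not affect bounded cohomology. But this device supplies no finite presentation, and the resulting groups map onto $\Z$. For finitely presented residually finite non-amenable groups, the strongest vanishing theorem we know is that of Monod for $S$-arithmetic groups \cite{Mo24}. It gives, for example, $H^k_b(\mathrm{SL}_n(\F_q[t]);\R)=0$ for $0<k<2(n-1)$, and for each group it covers only finitely many degrees. These results leave open the following question, for whose exact wording we know no printed source.

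\begin{question}
Is there a non-amenable boundedly acyclic group that is finitely presented and residually finite? Is there an infinite boundedly acyclic group that is residually finite and has property (T)?
\end{question}

We answer both parts with one explicit group. Consider five stacks, each holding a finite binary word, and the $\F_2$-vector space whose basis is the set of all such configurations. Let $R$ be the unital algebra generated by the operators that remove a prescribed letter from the top of one stack and then put a prescribed letter on top of the same or another stack. We call $R$ the \emph{stack algebra}.

\begin{thm}\label{intro:main}
For every $n\geq 4$ the group $\GL_n(R)$ is infinite, finitely presented, and residually finite, and it has property (T). This group and all of its finite-index subgroups are boundedly acyclic.
\end{thm}

If finite presentability is dropped, there is no restriction on subgroups beyond the obvious one.

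\begin{thm}\label{intro:embed}
Every countable residually finite group embeds into a finitely generated, residually finite, boundedly acyclic group with property (T).
\end{thm}

The vanishing in both theorems comes from an approximation property of algebras. Call an algebra \emph{matricial} if it is a finite product of full matrix algebras over $\F_2$. Idempotents $f$ and $f'$ are \emph{equivalent} if $f=ba$ and $f'=ab$ for some $a,b$.

\begin{defn}\label{defn:am}
A class $\cS$ of unital $\F_2$-algebras, possibly including the zero algebra, is \emph{almost matricial} if for every $S\in\cS$, finite $\Sigma\subseteq S$, and $N\geq 1$ there are a matricial subalgebra $B\subseteq S$ containing $1$ and an idempotent $p\in B$ such that:
\begin{enumerate}
\item $\Sigma p\subseteq B$;
\item for every idempotent $f\in B$, the corner $fSf$ is isomorphic to a member of $\cS$;
\item $1-p$ is one of $N$ pairwise orthogonal, pairwise equivalent idempotents of $S$.
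\end{enumerate}
\end{defn}

This is an algebraic relative of Lin's tracially AF algebras \cite{Li} and Matui's almost finite groupoids \cite{Ma}. By a \emph{transvection} of $S$ we mean a unit $1+fa(1-f)$, where $a\in S$ and $f\in S$ is idempotent.

\begin{thm}\label{intro:crit}
If $S$ belongs to an almost matricial class, then every subgroup of $S^\times$ that contains all transvections is boundedly acyclic.
\end{thm}

The proof displaces only a small corner, and only finitely many times. It shows that every $\ell^1$-cycle is homologous, at bounded cost, to a cycle of half its norm. The criterion also applies to algebras coming from topological dynamics.

\begin{cor}\label{intro:cross}
If an infinite polycyclic group $\Delta$ acts freely and minimally on a Cantor set $X$, then $\GL_n(C(X,\F_2)\rtimes\Delta)$ is boundedly acyclic for every $n\geq 1$.
\end{cor}

Several parts of the construction have precedents. Elementary groups over finitely generated rings with many matrix quotients were used by Kassabov \cite{Ka}, and property (T) for such groups is a theorem of Ershov and Jaikin-Zapirain \cite{EJ}. Khanh \cite{Kh} recently studied the general linear and Steinberg groups of the binary Leavitt algebra and proved that its unit group is finitely presented. Our algebra $R$ is the degree-zero part of a tensor power, and its finite presentability is analogous to that of the Stallings--Bieri groups. We treat only trivial coefficients. Our groups are not linear, and we do not decide whether a finitely generated non-amenable linear group can be boundedly acyclic.

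\subsection*{Outline}
Section \ref{sec:prelim} collects what we need about $\ell^1$-homology and $K$-theory. Theorem \ref{intro:crit} is proved in Section \ref{sec:crit}. In Section \ref{sec:stack} we define the stack algebra and give a finite presentation for it. In Section \ref{sec:markers} we build its finite approximations and use them to bound its stable rank, and in Section \ref{sec:K} we show that $K_1(R)=K_2(R)=0$. Theorems \ref{intro:main} and \ref{intro:embed} are deduced in Section \ref{sec:groups}, and Corollary \ref{intro:cross} in Section \ref{sec:cross}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Chains and fillings}
For a group $G$ set $C_j(G)=\ell^1(G\backslash G^{j+1})$, with the usual boundary $\partial$ of norm at most $j+1$. This is the $\ell^1$-completion of the bar complex, and its dual computes $H^*_b(G;\R)$. We write $z\sim_M z'$ if $z-z'=\partial w$ for some $w$ with $\|w\|\leq M$. A normed chain complex is \emph{$\kappa$-exact in degree $j$} if every $j$-cycle $z$ satisfies $z\sim_{\kappa\|z\|}0$. We call $G$ \emph{$(k,\kappa)$-acyclic} if $C_*(G)$ is $\kappa$-exact in degrees $1,\ldots,k$.

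If for every $k$ the group $G$ is $(k,\kappa)$-acyclic for some $\kappa$, then $G$ is boundedly acyclic. Indeed, a bounded $k$-cocycle then vanishes on cycles, so it descends to a bounded functional on $\partial C_k(G)$, and a Hahn--Banach extension is a bounded primitive.

We use three standard facts.
\begin{enumerate}
\item[(F1)] An inner automorphism acts on $C_*(G)$ by a map homotopic to the identity, with a homotopy of norm at most $j+1$ in degree $j$.
\item[(F2)] For $P\leq G$, the inclusion $C_*(P)\to\ell^1(P\backslash G^{*+1})$ is a homotopy equivalence, with all norms bounded in terms of the degree.
\item[(F3)] Every group is $(1,1)$-acyclic \cite{Mi}.
\end{enumerate}
The first two follow from the prism formula, using a $P$-equivariant retraction $G\to P$ for (F2). The third follows from the identity $[g]=\partial\sum_{i\geq0}2^{-i-1}[g^{2^i}|g^{2^i}]$ in bar notation. We also use that an epimorphism with amenable kernel induces isomorphisms in bounded cohomology \cite{Gr} and in $\ell^1$-homology \cite{Lo08}.

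\begin{lem}\label{lem:abelian}
For every $j\geq1$ there is $a_j$ with the following property. If $\rho$ is an idempotent endomorphism of a group $P$ and $\ker\rho$ is abelian, then $z\sim_{a_j\|z\|}\rho_*z$ for every cycle $z\in C_j(P)$.
\end{lem}

\begin{proof}
Let $Z_0$ be the closed space of $j$-cycles killed by $\rho_*$. It contains $z-\rho_*z$, and it consists of boundaries because $P\to\rho(P)$ has amenable kernel. The open mapping theorem, applied to $\partial\colon\partial^{-1}(Z_0)\to Z_0$, gives a constant for the pair $(P,\rho)$. Given any sequence of such pairs, their direct sum is again such a pair and retracts onto each of them, so its constant works for the whole sequence. Hence the optimal constants are uniformly bounded.
\end{proof}

The next lemma combines the K\"unneth argument of \cite{MM} with the use of many commuting conjugates, which is familiar from work on commutator length \cite{BIP,Ko}.

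\begin{lem}\label{lem:conj}
For all $k\geq2$, $\kappa$, and $N$ there is $M$ with the following property. Suppose that $L\leq G$ is $(k-1,\kappa)$-acyclic and has $N$ conjugates in $G$ that commute with one another elementwise. Then for every cycle $z\in C_k(L)$ there is a cycle $z'\in C_k(G)$ with $\|z'\|\leq\|z\|/N$ and $z\sim_{M\|z\|}z'$ in $C_*(G)$.
\end{lem}

\begin{proof}
Here $\sim$ means $\sim_{M'\|z\|}$ for some $M'$ depending only on $k,\kappa,N$. Since $\partial$ vanishes on $C_1(L)$, the complex $C_*(L)$ splits as $\R\oplus C_+$, where $C_+$ is the part in positive degrees. Put $h_0=0$. For $1\leq j\leq k-1$ and each $j$-simplex $\sigma$, let $h_j\sigma$ be a filling of the cycle $\sigma-h_{j-1}\partial\sigma$ provided by $\kappa$-exactness. This defines operators with norms bounded in terms of $k$ and $\kappa$, and $\partial h+h\partial=\mathrm{id}$ in degrees $1,\ldots,k-1$.

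Let $d\colon L\to L\times L$ be the diagonal. The Alexander--Whitney map sends $d_*z$ to $z\otimes1+1\otimes z+y$, where $y$ is a $k$-cycle in the $\ell^1$-completion of $C_+\otimes C_+$. The first factors in $y$ have degrees between $1$ and $k-1$, so $y=\partial(h\otimes1)y$. The shuffle map is a homotopy inverse of the Alexander--Whitney map. These maps and the homotopy are given by universal finite formulas, so their norms are bounded in terms of the degree. Thus $d_*z\sim(i_1)_*z+(i_2)_*z$, where $i_1,i_2$ are the inclusions of the factors. Consequently $(\phi\psi)_*z\sim\phi_*z+\psi_*z$ whenever $\phi,\psi\colon L\to G$ are homomorphisms with commuting images and $\phi\psi$ is their pointwise product.

Let $\phi_1,\ldots,\phi_N\colon L\to G$ be the given conjugations and let $\phi$ be their pointwise product. Induction and (F1) give $\phi_*z\sim\sum_i(\phi_i)_*z\sim Nz$. Take $z'=\phi_*z/N$.
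\end{proof}

\subsection{Rings and $K$-theory}
The \emph{stable rank} $\sr(S)$ of a unital ring $S$ is the least $d$ such that, whenever $a\in S^d$ and $a_0\in S$ form a right invertible row $(a,a_0)$, there is $w\in S^d$ with $a+a_0w$ right invertible. We write $E_n(S)$ for the group generated by the elementary matrices and $\St_n(S)$ for the Steinberg group. We rely on the following theorems.
\begin{enumerate}
\item[(K1)] We have $\sr(M_2(S))=1+\lceil(\sr(S)-1)/2\rceil$ \cite{Va71}. If an idempotent $f$ is \emph{full}, meaning $SfS=S$, then $\sr(S)\leq\sr(fSf)$ \cite{AG}.
\item[(K2)] If $n\geq\sr(S)+1$, then $E_n(S)$ is the kernel of $\GL_n(S)\to K_1(S)$ \cite{Va69}. If $n\geq\sr(S)+2$, then the kernel of $\St_n(S)\to E_n(S)$ is isomorphic to $K_2(S)$ \cite{vdK,ST}.
\item[(K3)] If $S$ is a finitely presented ring and $n\geq4$, then $\St_n(S)$ is finitely presented \cite{KM}.
\item[(K4)] If $S$ is a finitely generated ring and $n\geq3$, then $E_n(S)$ has property (T) \cite[Thm.~1.1]{EJ}.
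\item[(K5)] Let $A$ be a directed union of unital matricial subalgebras, and let $\Pi\cong\Z^d$ act on $A$. There is a spectral sequence, natural in $A$,
\[E^2_{ij}=H_i(\Pi;K_j(A))\ \Longrightarrow\ K_{i+j}(A\rtimes\Pi).\]
\item[(K6)] Rings with local units satisfy excision in $K$-theory \cite{Su}, \cite[\S2]{ABC}. Their $K$-groups are the direct limits of those of their unital corners.
\end{enumerate}

Statement (K5) is obtained as follows. The group $\Pi$ satisfies the Farrell--Jones conjecture with coefficients \cite{BFL}, which covers crossed products \cite{BR}. The ring $A$ is regular supercoherent, because every polynomial ring over it in finitely many variables is a flat directed union of regular Noetherian rings. Its twisted Nil groups therefore vanish in all degrees \cite{Wa}, \cite[\S7]{ABC}. By the transitivity principle, the assembly map for the trivial family is an isomorphism, and (K5) is the Atiyah--Hirzebruch spectral sequence of its source.

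\section{Almost matricial algebras}\label{sec:crit}

In this section we prove Theorem \ref{intro:crit}. The main step moves a cycle into a point stabilizer at a cost independent of how small that stabilizer is. This is possible when the simplices of the cycle see only one orbit of a finite subgroup, and that subgroup accounts for all coincidences among them.

\begin{prop}\label{prop:compress}
For all $k\geq2$ and $\kappa$ there is $C$ with the following property. Let $G$ act on a set, let $o$ be a point with stabilizer $P$, let $H\leq G$ be finite, and put $Z=H\cdot o$. Assume for every $j\geq0$ that:
\begin{enumerate}
\item[(a)] two elements of $Z^{j+1}$ in the same $G$-orbit are in the same $H$-orbit;
\item[(b)] the stabilizer $G_\tau$ of each $\tau\in Z^{j+1}$ is $(k-1,\kappa)$-acyclic.
\end{enumerate}
Let $z\in C_k(G)$ be a chain supported on simplices $[g_0,\ldots,g_k]$ with all $g_i\cdot o\in Z$. Then $z=z'+\partial w+e$, where $z'\in C_k(P)$ is a cycle and
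\[\|z'\|\leq C\|z\|,\qquad \|w\|\leq C\|z\|,\qquad \|e\|\leq C\|\partial z\|.\]
\end{prop}

\begin{proof}
All fillings below have norm at most a constant times the norm of the cycle being filled, and all constants depend only on $k$ and $\kappa$. Put $Y_j=G\cdot Z^{j+1}$ and
\[D_{i,j}=\ell^1\big(G\backslash(G^{i+1}\times Y_j)\big).\]
Let $\partial'$ and $\partial''$ be the boundaries in the two variables, and let $D$ be the total complex with boundary $\partial'+(-1)^i\partial''$.

The row $D_{*,j}$ is the $\ell^1$-sum of the complexes $\ell^1(G_\tau\backslash G^{*+1})$, as $\tau$ runs over orbit representatives in $Y_j$. By (b) and (F2), cycles in this row of degrees $1,\ldots,k-1$ can be filled. Let $Q_j=\ell^1(G\backslash Y_j)$. The augmentation $\varepsilon\colon D_{0,j}\to Q_j$ has an isometric linear section, and elements of its kernel are filled in the row by sending $[g;\tau]$ to $[1,g;\tau]$ for chosen representatives.

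By (a) we have $Q_j=\ell^1(H\backslash Z^{j+1})$. Hence $Q_*$ is $1$-exact in positive degrees, by means of the averaged cone
\[[y_0,\ldots,y_j]\longmapsto\frac1{|Z|}\sum_{y\in Z}[y,y_0,\ldots,y_j].\]

We claim that for $1\leq n\leq k$, every $n$-cycle $\zeta=\sum_i\zeta_{i,n-i}$ of $D$ is homologous to a cycle in $D_{n,0}$, with all norms bounded by a constant times $\|\zeta\|$. The chain $\varepsilon\zeta_{0,n}$ is a cycle of $Q_*$. Fill it, lift the filling to $D_{0,n+1}$, and subtract the boundary of the lift from $\zeta$. Now $\varepsilon\zeta_{0,n}=0$. Fill $\zeta_{0,n}$ in its row and subtract the total boundary of this filling, so that $\zeta_{0,n}=0$. Suppose inductively that $1\leq i\leq n-1$ and that all components with first index less than $i$ vanish. Then $\partial'\zeta_{i,n-i}=0$, and this component can be removed in the same way. This proves the claim. Taking $n=k-1$ and then filling in the row $D_{*,0}$, we see that every $(k-1)$-cycle of $D$ can be filled.

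On the subcomplex of $C_*(G)$ spanned by the simplices with $(g_0\cdot o,\ldots,g_n\cdot o)\in Y_n$, the Alexander--Whitney formula
\[A[g_0,\ldots,g_n]=\sum_{i=0}^n[g_0,\ldots,g_i;\ g_i\cdot o,\ldots,g_n\cdot o]\]
defines a chain map into $D$. Let $\pr\colon D\to C_*(G)$ forget the second variable on $D_{*,0}$ and vanish on the other rows. This is a chain map, and $\pr\circ A$ is the inclusion.

Let $e'$ be a filling of the cycle $A\partial z$. Then $Az-e'$ is a cycle of norm at most a constant times $\|z\|$. By the claim and (F2), it equals $z'+\partial w'$ for a cycle $z'\in C_k(P)\subseteq D_{k,0}$, where $\|z'\|$ and $\|w'\|$ are at most a constant times $\|z\|$. Apply $\pr$ to finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:crit}]
Fix an almost matricial class $\cS$. Let $\mathcal G$ consist of all subgroups $G\leq S^\times$, for $S\in\cS$, that contain the transvections of $S$. We show by induction on $k$ that there is $\kappa_k$ for which every member of $\mathcal G$ is $(k,\kappa_k)$-acyclic. The case $k=1$ is (F3), so let $k\geq2$.

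First consider $G\leq S^\times$ in $\mathcal G$, a finite set $\Sigma\subseteq G$, and any $B,p$ as in Definition \ref{defn:am}. Let $G$ act on $S$ by left multiplication, and put $o=p$, $H=B^\times$, and $Z=Hp$. The finite group $H$ lies in $G$, since $\GL_d(\F_2)$ is generated by elementary matrices.

As $B$ is semisimple, every isomorphism between right ideals of $B$ extends to an automorphism of the right module $B$, and so is left multiplication by an element of $H$. For $g\in\Sigma$ we apply this to the isomorphism $pB\to gpB$ and obtain $gp\in Z$. If $gy_i=y_i'$ for some $g\in G$ and $y_i,y_i'\in Z$, we apply it to $\sum y_iB\to\sum y_i'B$ and obtain condition (a) of Proposition \ref{prop:compress}.

For condition (b), let $\tau=(y_0,\ldots,y_j)\in Z^{j+1}$. Write $\sum y_iB=fB$ with $f\in B$ idempotent, and put $f'=1-f$. Then $G_\tau=\{g\in G:gf=f\}$, and each of its elements has the triangular form $g=f+fgf'+f'gf'$. The element $\rho(g)=f+f'gf'$ differs from $g$ by a transvection. So $\rho$ is an idempotent endomorphism of $G_\tau$ with abelian kernel $1+fSf'$. Its image is a subgroup of $(f'Sf')^\times$ containing all transvections, and thus is isomorphic to a member of $\mathcal G$. By induction and Lemma \ref{lem:abelian}, condition (b) holds with $\kappa=\kappa_{k-1}+\max_{j<k}a_j$.

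Let $L$ be the image of $\rho$ for $\tau=(p)$, so that $L\subseteq1+f_1Sf_1$ with $f_1=1-p$. Let $f_1,\ldots,f_N$ be the idempotents in Definition \ref{defn:am}(3). For $i\geq2$ choose $u_i\in f_iSf_1$ and $v_i\in f_1Sf_i$ with $v_iu_i=f_1$ and $u_iv_i=f_i$. The product of transvections $(1+u_i)(1+v_i)(1+u_i)$ conjugates $f_1$ to $f_i$. Thus $L$ has $N$ commuting conjugates in $G$.

Now let $C$ be the constant of Proposition \ref{prop:compress} for $k$ and $\kappa$, and fix $N\geq4C$. These choices do not depend on $G$. Let $z\in C_k(G)$ be a cycle of norm $1$. Truncate it to a finitely supported chain $z_0$ with $\|z-z_0\|\leq\eta$, where $(1+C(k+1))\eta\leq1/4$. Let $\Sigma$ contain the entries of a representative of each simplex of $z_0$, and choose $B,p$ for $\Sigma$ and $N$. The proposition gives
\[z_0=z_1+\partial w+e,\qquad\|z_1\|,\|w\|\leq C,\qquad\|e\|\leq C(k+1)\eta,\]
with $z_1$ a cycle in the stabilizer of $p$. Lemma \ref{lem:abelian} moves $z_1$ into $L$ without increasing its norm, and Lemma \ref{lem:conj} then replaces it by a cycle $z_2$ of norm at most $C/N\leq1/4$. Therefore
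\[z\sim_M z_2+e+(z-z_0),\]
where $M$ is independent of $G$ and $z$, and the right side is a cycle of norm at most $1/2$. Iterating and summing the geometric series of fillings gives $z\sim_{2M}0$. This completes the induction.
\end{proof}

\section{The stack algebra}\label{sec:stack}

Let $\Omega$ be the set of $5$-tuples of finite binary words. We call its elements \emph{states} and their coordinates \emph{stacks}, and we read each stack from its top, which is on the left. Write $|\omega|$ for the total length of $\omega$, and $u\omega$ for coordinatewise concatenation. The ten states of total length one are called \emph{letters}, and each of them belongs to one stack.

Let $V$ be the $\F_2$-vector space with basis $\Omega$. For $u\in\Omega$ define operators on $V$ by
\[x_u\omega=u\omega,\qquad y_u(u\omega)=\omega,\qquad y_u\omega'=0\ \text{ if }\omega'\notin u\Omega.\]
Each $y_vx_u$ is zero or has the form $x_{u'}y_{v'}$, so the operators $x_uy_v$ span an algebra $T$. They are linearly independent, as one sees by applying a supposed relation to a state $v$ of least length among those occurring in it. The algebra $T$ is the fifth tensor power of its one-stack analog, the binary Cohn algebra. It is graded by $\Z^5$, where the degree of $x_uy_v$ is $(|u_i|-|v_i|)_i$. The \emph{stack algebra} is the part of total degree zero,
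\[R=\mathrm{span}\{x_uy_v:|u|=|v|\}.\]

\begin{thm}\label{thm:fp}
The ring $R$ is finitely presented.
\end{thm}

We will lift the operations $a\mapsto x_\alpha ay_\beta$ to a finitely presented algebra. On words that avoid some stack, these operations can be performed by multiplying by generators. With five stacks, every defining relation avoids one.

\begin{proof}
Let $\tilde R$ be the unital $\F_2$-algebra with generators $e(\alpha,\beta)$, for letters $\alpha,\beta$, and the following relations.
\begin{enumerate}
\item[(R1)] $e(\alpha,\beta)e(\beta,\gamma)=e(\alpha,\gamma)$.
\item[(R2)] $e(\alpha,\beta)e(\gamma,\delta)=0$ if $\beta\neq\gamma$ belong to the same stack.
\item[(R3)] $e(\alpha,\beta)$ commutes with $e(\gamma,\delta)$ if the two involve no common stack.
\item[(R4)] $e(\alpha,\beta)e(\gamma,\delta)=e(\gamma,\beta)e(\alpha,\delta)$ if $\alpha,\beta,\gamma$ belong to distinct stacks.
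\item[(R5)] $e(\alpha,\beta)e(\gamma,\delta)=e(\alpha,\delta)e(\gamma,\beta)$ if $\beta,\gamma,\delta$ belong to distinct stacks.
\item[(R6)] $e(\beta,\beta)e(\gamma,\gamma)=e(\beta,\iota)e(\gamma,\beta)e(\iota,\gamma)$ if $\beta,\gamma,\iota$ belong to distinct stacks.
\end{enumerate}
Operators on different stacks commute, $y_\alpha x_\alpha=1$, and $y_\beta x_\gamma=0$ for distinct letters of one stack. Hence $e(\alpha,\beta)\mapsto x_\alpha y_\beta$ defines a homomorphism $a\mapsto\bar a$ from $\tilde R$ to $R$.

If $w$ is a word in the generators that avoids the stack of a letter $\iota$, put $\Phi_{\alpha\beta}(w)=e(\alpha,\iota)\,w\,e(\iota,\beta)$. For another such letter $\iota'$, the generator $e(\iota,\iota')$ commutes with $w$ by (R3). So (R1) shows that $\Phi_{\alpha\beta}(w)$ does not depend on $\iota$. For the same reason,
\begin{equation}\label{eq:mult}
\Phi_{\alpha\beta}(a)\Phi_{\beta\gamma}(b)=\Phi_{\alpha\gamma}(ab)
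\end{equation}
whenever $a,b$ are words that avoid a common stack.

Fix a letter $o$. Each relation involves at most four stacks. Thus, by \eqref{eq:mult}, the values of $\Phi_{oo}$ on generators define a unital homomorphism $\theta\colon\tilde R\to e(o,o)\tilde Re(o,o)$. We extend the definition of $\Phi_{\alpha\beta}$ to all of $\tilde R$ by $\Phi_{\alpha\beta}(a)=e(\alpha,o)\theta(a)e(o,\beta)$. Then \eqref{eq:mult} holds for all $a,b\in\tilde R$, and $\Phi_{\alpha\beta}(a)$ maps to $x_\alpha\bar ay_\beta$.

From \eqref{eq:mult}, (R2), and (R6), respectively, we obtain
\begin{equation}\label{eq:left}
e(\gamma,\delta)\Phi_{\alpha\beta}(a)=
\begin{cases}
\Phi_{\gamma\beta}(a)&\text{if }\delta=\alpha,\\
0&\text{if $\delta\neq\alpha$ belong to the same stack},\\
\Phi_{\gamma\beta}(e(\alpha,\delta)a)&\text{otherwise}.
\end{cases}
\end{equation}
For the last case, insert $e(\delta,\delta)e(\alpha,\alpha)=\Phi_{\delta\alpha}(e(\alpha,\delta))$ between the two factors. Next, put $c=\Phi_{\alpha\beta}(e(\alpha',\beta'))=e(\alpha,\iota)e(\alpha',\beta')e(\iota,\beta)$, with $\iota$ outside the stacks of the other four letters. By \eqref{eq:mult},
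\[\Phi_{\alpha\beta}(\Phi_{\alpha'\beta'}(a))=c\cdot\Phi_{\beta\beta}(\Phi_{\beta'\beta'}(a))=\Phi_{\alpha\alpha}(\Phi_{\alpha'\alpha'}(a))\cdot c.\]
By (R4), the middle expression is unchanged on exchanging $\alpha$ and $\alpha'$ when they belong to different stacks. By (R5), the last expression has the same property for $\beta$ and $\beta'$.

Two factorizations of a state into letters differ by exchanges of adjacent letters from different stacks. Therefore
\[\nu(u,v)=\Phi_{\alpha_1\beta_1}\circ\cdots\circ\Phi_{\alpha_l\beta_l}(1)\]
depends only on $u=\alpha_1\cdots\alpha_l$ and $v=\beta_1\cdots\beta_l$. By \eqref{eq:left} and induction on $l$, the product of a generator with $\nu(u,v)$ is zero or another element of this form. So these elements span $\tilde R$. They map to the basis elements $x_uy_v$ of $R$, and hence $\tilde R\cong R$.
\end{proof}

\section{Markers and finite approximations}\label{sec:markers}

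We approximate $R$ by cutting each stack at the first occurrence of a long marker word, as is common in symbolic dynamics \cite{Kr}. To prepare for Theorem \ref{intro:embed}, we work in a somewhat larger algebra.

\subsection{Local sets and tame operators}
For $U\subseteq\Omega$ let $1_U$ be the coordinate projection onto the span of $U$. For $J\subseteq\{1,\ldots,5\}$ let $\Omega_J$ be the set of states whose stacks outside $J$ are empty. Then $\varepsilon_J=1_{\Omega_J}$ lies in $R$. Indeed, it is the product over the stacks outside $J$ of the projections $1-x_\alpha y_\alpha-x_\beta y_\beta$, where $\alpha,\beta$ are the two letters of the stack.

A set $U$ is \emph{$L$-local} if membership in $U$ depends only on the first $L$ letters of each stack (on the whole stack, if it is shorter). It is \emph{local} if this holds for some $L\geq1$. The $L$-local sets are the unions of the finitely many \emph{atoms} $u\Omega_J$, where all $|u_i|\leq L$ and $J=\{i:|u_i|=L\}$. The projection onto an atom is $x_u\varepsilon_Jy_u\in R$.

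The \emph{shape} of an atom is the vector $(|u_i|)_i$. Projections onto atoms of the same shape are equivalent in $R$, through the elements $x_{u'}\varepsilon_Jy_u$. The \emph{density} of an $L$-local set in a shape is the proportion of atoms of that shape which it contains.

A word is \emph{$(r,s)$-bad} if it has length at least $r+s$ and its letters in positions $r+1,\ldots,r+s$ are all $0$. Let $g_{r,s}\in R$ be the projection onto the states with no $(r,s)$-bad stack. These projections increase with the interval $[r+1,r+s]$.

Call an operator $a$ on $V$ \emph{tame} if for every $r$ there is $r'$ such that for every $s'$ there is $s$ with
\[a\,g_{r',s'}\in g_{r,s}T.\]
If $r'$ works, then so does any larger integer. It follows that sums and products of tame operators are tame. For a letter $\alpha$, both $x_\alpha$ and $y_\alpha$ are tame, with $r'=r+1$ and $s=s'+2$. Let $\hat R\supseteq R$ be the algebra of tame operators that preserve total length. For every finite $\Sigma\subseteq\hat R$ there is $r_0$ such that
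\begin{equation}\label{eq:tame}
\Sigma\,g_{r_0,s_0}\subseteq R\quad\text{for all }s_0\geq1.
\end{equation}

\subsection{Cells}
Fix $r,s\geq1$, put $m=2r+s$, and let $\mu=0^m1$. Two occurrences of $\mu$ in a word cannot overlap. Let $\cH_l$ be the set of states of total length $l$ in which no stack contains $\mu$. Let $\mu_J$ be the state with $\mu$ in the stacks indexed by $J$ and nothing in the others.

The \emph{cells} $[J,h]=h\mu_J\Omega_J$, for $h\in\bigcup_l\cH_l$, are local sets that partition $\Omega$. Here $J$ records which stacks contain $\mu$, and $h$ records what lies above its first occurrences, together with the remaining stacks. Each cell is contained in or disjoint from any given $r$-local set. For $h,h'\in\cH_l$ the element
\[b^J_{h',h}=x_{h'\mu_J}\,\varepsilon_J\,y_{h\mu_J}\in R\]
maps $[J,h]$ onto $[J,h']$ and kills all other states. For fixed $(J,l)$ these are the matrix units of a matrix algebra $B_{J,l}$, and distinct algebras $B_{J,l}$ annihilate each other.

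Call $[J,h]$ \emph{good} if no stack of $h\mu_J$ is $(r,s)$-bad. Since $|\mu|>r+s$, a state lies in a good cell exactly when none of its stacks is $(r,s)$-bad. An element of $R$ has \emph{width at most $r$} if it is a sum of terms $x_uy_v$ with $|u|=|v|\leq r$.

\begin{lem}\label{lem:cell}
If $a\in R$ has width at most $r$, $h\in\cH_l$, and $[J,h]$ is good, then $a\,b^J_{h,h}\in B_{J,l}$.
\end{lem}

\begin{proof}
We may assume $a=x_uy_v$. For $i\in J$ we have $|h_i|\geq r$, as otherwise $h_i\mu$ would be bad. So $a$ kills the cell unless $h=vh''$ for some $h''$. In that case put $h'=uh''$. It suffices to show that $h'\in\cH_l$, for then $a\,b^J_{h,h}=b^J_{h',h}$.

An occurrence of $\mu$ in $u_ih_i''$ must begin inside $u_i$. Then $h_i''$ begins with at least $m-r=r+s$ zeros. Since $|v_i|\leq r$, the word $h_i=v_ih_i''$ is bad, a contradiction.
\end{proof}

Let $\cS$ be the class of algebras $S$ satisfying $1_UR1_U\subseteq S\subseteq1_U\hat R1_U$ for some local set $U$. If $R\subseteq S_0\subseteq\hat R$ and $u_1,\ldots,u_n$ are distinct states with the same vector of stack lengths, then
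\begin{equation}\label{eq:matrix}
M_n(S_0)\cong\bigoplus_{i,j}x_{u_i}S_0\,y_{u_j}\in\cS,
\end{equation}
with $U=\bigcup_iu_i\Omega$. When $S_0=R$, this algebra is exactly $1_UR1_U$.

\begin{thm}\label{thm:am}
The class $\cS$ is almost matricial.
\end{thm}

\begin{proof}
Let $S\in\cS$ have unit $1_U$, where $U$ is $L_0$-local, and let $\Sigma$ and $N$ be given. Put $\delta=2^{-5L_0}/N$. Take $r_0$ as in \eqref{eq:tame}, choose $s_0$ with $5\cdot2^{-s_0}\leq\delta/3$, and write $g=g_{r_0,s_0}$. Choose $r\geq\max(L_0,r_0+s_0)$ so that all elements of $\Sigma g$ have width at most $r$. Form the cells for $r$ and $s=s_0$. Finally, choose $t\geq1$ with $5(1-2^{-m-1})^t\leq\delta/3$, and put $L=t(m+1)$.

Let $B$ be spanned by $1_U$ and the elements $b^J_{h',h}$ for which $|h|\leq5L$ and both cells lie in $U$. This is a matricial subalgebra of $S$. Let $p$ be the sum of those $b^J_{h,h}\in B$ whose cell is good and lies in the range of $g$. Then $\Sigma p=1_U\Sigma gp\subseteq B$ by Lemma \ref{lem:cell}, which is condition (1). Every idempotent of $B$ is conjugate in $B$ to $1_{U'}$ for some local $U'\subseteq U$, which gives condition (2).

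For condition (3), let $X$ be the set of states having a stack that is $(r_0,s_0)$-bad, or is $(r,s)$-bad, or has length at least $L$ and no occurrence of $\mu$ in its first $L$ letters. This set is $L$-local. Splitting the first $L$ letters into $t$ blocks of length $m+1$, we see that its density in every shape is at most
\[5\cdot2^{-s_0}+5\cdot2^{-s}+5(1-2^{-m-1})^t\leq\delta.\]
A state outside $X$ lies in a good cell $[J,h]$ with $|h|\leq5L$, and in the range of $g$. Hence $1_U-p\leq1_{U\cap X}$.

In every shape the density of $U$ is either zero or at least $2^{-5L_0}=N\delta$. By matching atoms of equal shape, we find that $1_{U\cap X}$ is one of $N$ orthogonal equivalent idempotents of $1_UR1_U$. Restricting these equivalences to $1_U-p$ proves (3).
\end{proof}

\subsection{Stable rank}
The same cells bound the stable rank. What matters now is that a fixed proportion of the cells in each algebra $B_{J,l}$ that we use are good, independently of $r$.

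\begin{prop}\label{prop:sr}
If $R\subseteq S\subseteq\hat R$, then $\sr(S)\leq20480$. Moreover, $\sr(R)\leq2$.
\end{prop}

\begin{proof}
Put $d=10240$. We claim that for every row $a\in S^{2d}$ there are a column $v$ and a row $w$ over $R$ with $av=0$ and $wv=1$. This gives the first assertion, because $a\lambda+a_0\lambda_0=1$ then implies
\[(a+a_0w)\big((1-vw)\lambda+v\lambda_0\big)=1.\]

Take $r_0$ as in \eqref{eq:tame} for the entries of $a$, and put $g=g_{r_0,1}$. Choose $r>r_0$ so that the entries of $ag$ have width at most $r$, and put $l_0=25(r+1)$. Choose $s>l_0$ and then $t\geq2$ so that
\[5l_02^{-m-1}+5(1-2^{-m-1})^t\leq1/2,\]
and put $L=t(m+1)$. Call $(J,l)$ \emph{admissible} if $l\leq5L$ and either $l\geq l_0$ or $J=\varnothing$. Let $B$ be the product of the algebras $B_{J,l}$ over admissible pairs, and let $f$ be its unit.

Let $X$ be the set of states having a stack in which $\mu$ begins at one of the first $l_0$ positions, or a stack of length at least $L$ with no occurrence of $\mu$ in its first $L$ letters. Then $X$ is $L$-local, has density at most $1/2$ in every shape, and satisfies $1-f\leq1_X$. Matching its atoms with atoms outside $X$ gives $c\in fR$ and $c'\in R$ with $c'c=1-f$.

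Call a cell \emph{usable} if it is good and lies in the range of $g$. We check that for each admissible $(J,l)$, at least $1/5120$ of the cells $[J,h]$ with $h\in\cH_l$ are usable. If $J=\varnothing$ and $l<l_0$, then $\cH_l$ consists of all states of length $l$. All these cells are good, and at least $1/32$ of them lie in the range of $g$.

If $l\geq l_0$, put $l'=l-5(r+1)$. Each element of $\cH_l$ has a stack of length at least $5(r+1)$. Deleting that many letters from its top shows that
\[|\cH_l|\leq5\cdot2^{5r+5}|\cH_{l'}|.\]
On the other hand, let $h'\in\cH_{l'}$, and let $u_1,\ldots,u_5$ be words of length $r$ with the letter $1$ in position $r_0+1$. Then $h=(u_i1h_i')_i$ lies in $\cH_l$ and $[J,h]$ is usable. This yields $2^{5r-5}|\cH_{l'}|$ usable cells, as required.

Let $p\in B$ be the sum of the projections onto usable cells, and let $(a_1,\ldots,a_d)$ be either half of $a$. By Lemma \ref{lem:cell}, the formula $(v_i)\mapsto\sum a_iv_i$ defines a map of right $B$-modules $(pB)^d\to B$. Since $d=2\cdot5120$, each simple module occurs in the source at least twice as often as in the target. So the kernel contains a copy of $B$, which is a direct summand of $B^d$ by semisimplicity. We obtain a column over $B$ that is killed by this half of $a$ and has a left inverse over $B$.

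Denote the two columns by $v',v''$ and their left inverses by $w',w''$, so that $w'v'=w''v''=f$. The column $v=(v';v''c)$ and the row $w=(w',c'w'')$ satisfy $av=0$ and $wv=f+c'c=1$. This proves the claim.

For the second assertion, write $R=\F_2\times R'$, where the first factor corresponds to the empty state. Let $U$ be the set of states whose first stack is non-empty. The commuting idempotents $x_\alpha y_\alpha$, for letters $\alpha$, are all equivalent, and their join is the unit of $R'$. So $1_U$ is full in $R'$. Since $1_UR1_U\cong M_2(R)$, (K1) gives
\[\sr(R)=\sr(R')\leq1+\lceil(\sr(R)-1)/2\rceil.\]
As $\sr(R)$ is finite, it is at most $2$.
\end{proof}

\section{\texorpdfstring{$K$}{K}-theory of the stack algebra}\label{sec:K}

The remaining ingredient allows us to identify $\GL_n(R)$ with a Steinberg group. For $h\in\Z$ let $\pi_h\in R$ be the projection onto the states of total length less than $h$. It is central in $R$ and is zero when $h\leq0$. For $h>0$, the idempotent $1-\pi_h$ is the join of the commuting idempotents $x_uy_u$ with $|u|=h$.

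\begin{thm}\label{thm:K}
We have $K_1(R)=K_2(R)=0$.
\end{thm}

We will realize $R$ as a corner of a crossed product. Let $D$ be the ring of finitely supported matrices $(d_{ab})_{a,b\in\Z^5}$ in which $d_{ab}\in T$ is homogeneous of degree $a-b$. Write $(t)_{ab}$ for the matrix with single entry $t$ in position $(a,b)$, and put $1_a=(1)_{aa}$.

\begin{lem}\label{lem:D}
The ring $D$ is a directed union of matricial algebras, and $K_0(D)$ is free abelian on the classes $[1_a]$, $a\in\Z^5$.
\end{lem}

\begin{proof}
Since $D$ is the fifth tensor power of its one-stack analog, it suffices to treat one stack. Let $q=1-x_0y_0-x_1y_1$ be the projection onto the empty word. For integers $c_0\leq c_1$, consider the span of the elements $(x_uy_v)_{c+|u|,c+|v|}$ with $c\geq c_0$ and $c+|u|,c+|v|\leq c_1$. These spans form a directed family with union the whole ring.

Put $q_{c_0}=1$ and $q_c=q$ for $c>c_0$. The identity $x_uy_v=x_uqy_v+x_{u0}y_{v0}+x_{u1}y_{v1}$ shows that our span is also spanned by the elements
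\[(x_uq_cy_v)_{c+|u|,c+|v|},\qquad c_0\leq c\leq c_1,\quad |u|,|v|\leq c_1-c.\]
For fixed $c$ these are matrix units. Elements with different values of $c$ multiply to zero, because $y_wq=0=qx_w$ for every non-empty word $w$. So the span is matricial. Its $K_0$ has the basis consisting of $[1_{c_0}]$ and $[(q)_{cc}]=[1_c]-2[1_{c-1}]$ for $c_0<c\leq c_1$. The classes $[1_c]$ with $c_0\leq c\leq c_1$ therefore form a basis too. Now pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
Let $\sigma\colon\Z^5\to\Z$ be the sum of the coordinates. Its kernel $\Pi\cong\Z^4$ acts on $D$ by translating the indices. By Lemma \ref{lem:D}, $K_0(D)$ is a free $\Z[\Pi]$-module. Also $K_j(D)=0$ for $j<0$ and $j=1,2$, since this holds for $\F_2$. Apply (K5) to the unitalization $D\oplus\F_2$, and split off the contribution of $\F_2$ using (K6). We obtain
\[K_i(D\rtimes\Pi)\cong H_i(\Pi;K_0(D))=0\qquad(i=1,2).\]

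It remains to show that $K_i(R)$ injects into this group. For a finite set $I\subseteq\Z^5$ containing $0$, let $A_I$ be the corner of $D\rtimes\Pi$ with unit $\sum_{a\in I}1_a$. Summing over $\Pi$ identifies $A_I$ with the ring of $I\times I$ matrices whose $(a,b)$ entry is an element of $T$ of total degree $\sigma(a)-\sigma(b)$. In particular, $1_0A_I1_0=R$.

The idempotent $\zeta=\sum_{a\in I}(\pi_{\sigma(a)})_{aa}$ is central in $A_I$, and $\zeta1_0=0$. We claim that $1_0$ is full in $(1-\zeta)A_I$. If $\sigma(a)\leq0$, then $1_a=(y_u)_{a0}(x_u)_{0a}$ for any $u$ of length $-\sigma(a)$. If $\sigma(a)>0$, then $(1-\zeta)1_a$ is the join of the commuting idempotents $(x_u)_{a0}(y_u)_{0a}$ with $|u|=\sigma(a)$. In both cases $(1-\zeta)1_a$ lies in the ideal generated by $1_0$, which proves the claim.

By Morita invariance, $K_i(R)\to K_i(A_I)$ is injective for every $I$. Hence so is the map to the direct limit $K_i(D\rtimes\Pi)$.
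\end{proof}

\section{Residually finite Kazhdan groups}\label{sec:groups}

We now combine the preceding sections. The algebra $\hat R$ acts faithfully on $V$ and preserves the finite-dimensional subspace spanned by the states of each given length. So $\GL_n(S)$ is residually finite for every unital subalgebra $S\subseteq\hat R$.

\begin{proof}[Proof of Theorem \ref{intro:main}]
Let $n\geq4$ and $\Gamma=\GL_n(R)$. This group is residually finite, and it is infinite because $R$ is. By Proposition \ref{prop:sr}, Theorem \ref{thm:K}, and (K2), we have $\Gamma=E_n(R)\cong\St_n(R)$. Theorem \ref{thm:fp}, (K3), and (K4) show that $\Gamma$ is finitely presented and has property (T). It is boundedly acyclic by \eqref{eq:matrix} and Theorems \ref{thm:am} and \ref{intro:crit}.

Let $\Gamma_1\leq\Gamma$ have finite index, and let $\Gamma_0\leq\Gamma_1$ be a finite-index normal subgroup of $\Gamma$. Write $e_{ij}(a)$ for the elementary matrices. The set $I=\{a\in R:e_{ij}(a)\in\Gamma_0\}$ is independent of $i\neq j$ and is an additive subgroup of finite index. It is a two-sided ideal, because $[e_{12}(a),e_{23}(b)]=e_{13}(ab)$.

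Suppose $|u|=h$. As $u',u''$ range over the states with the same stack lengths as $u$, the elements $x_{u'}y_{u''}$ span a copy of the simple ring $M_{2^h}(\F_2)$. For $h$ large this ring has more elements than $R/I$, so it is contained in $I$. Thus $x_uy_u\in I$ whenever $|u|=h$, and so $1-\pi_h\in I$.

Now $\Gamma=E_n(\pi_hR)\times\Gamma'$, where the first factor is finite and $\Gamma'=E_n((1-\pi_h)R)\leq\Gamma_0$. Hence $\Gamma_1$ is also the product of a finite group with $\Gamma'$. Therefore $H_b^*(\Gamma_1;\R)\cong H_b^*(\Gamma';\R)\cong H^*_b(\Gamma;\R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:embed}]
Every countable residually finite group embeds into a finitely generated residually finite group \cite{Wi}, and every such group embeds into a finitely generated perfect residually finite group \cite{KS}. So let $\Lambda$ be of the last kind. Choose homomorphisms $\rho_j\colon\Lambda\to\mathrm{Sym}(\{0,1\}^j)$, $j\geq0$, whose kernels intersect trivially. Let $\lambda\in\Lambda$ act on $\Omega$ by changing the first stack according to the rule
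\[0^j1ww'\longmapsto0^j1\,\rho_j(\lambda)(w)\,w'\qquad(|w|=j),\]
and by fixing all states whose first stack is not of this form. This is a faithful action that preserves length.

We check that each $\lambda$ is tame. Given $r$, put $r'=2r$, and consider a state in the range of $g_{r',s'}$. If the rule applies to it, then $j<r'+s'$. Only finitely many $\rho_j$ are thus involved, so $\lambda g_{r',s'}\in R$. If $j\geq r$, the new first stack has a $1$ in position $j+1\in[r+1,r'+s']$. If $j<r$, no position beyond $r'$ has changed. In either case, and also when the state is fixed, its image lies in the range of $g_{r,r+s'}$. Hence $\Lambda\subseteq\hat R$.

Let $S$ be the finitely generated ring generated by $R$ and $\Lambda$, and let $n>20480$. By Proposition \ref{prop:sr} and (K2), the group $G=E_n(S)$ is the kernel of $\GL_n(S)\to K_1(S)$. It contains the copy $\mathrm{diag}(\Lambda,1,\ldots,1)$ of $\Lambda$, since $\Lambda$ is perfect. It also contains every transvection of $M_n(S)$, since a transvection is unitriangular for a direct sum decomposition of $S^n$ and so is trivial in $K_1(S)$. By \eqref{eq:matrix} and Theorems \ref{thm:am} and \ref{intro:crit}, $G$ is boundedly acyclic. It is residually finite, and by (K4) it has property (T) and is therefore finitely generated.
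\end{proof}

\section{Crossed products}\label{sec:cross}

For crossed products, F{\o}lner tilings take the place of cells. Let a polycyclic group $\Delta$ act freely on a Cantor set $X$. Conley, Jackson, Marks, Seward, and Tucker-Drob \cite[Thms.~1.3 and 1.4]{CJMST} proved the following. For every finite $K\subseteq\Delta$ containing $1$ and every $\delta>0$, there are finitely many finite sets $F_i\subseteq\Delta$ with $|KF_i\setminus F_i|<\delta|F_i|$, and clopen sets $C_i\subseteq X$, such that the sets $fC_i$, $f\in F_i$, partition $X$.

\begin{proof}[Proof of Corollary \ref{intro:cross}]
Put $A=M_n(C(X,\F_2)\rtimes\Delta)$. By Theorem \ref{intro:crit}, it suffices to show that the corners $1_UA1_U$, for clopen $U\subseteq X\times\{1,\ldots,n\}$, form an almost matricial class.

Let $U\neq\varnothing$, $\Sigma$, and $N$ be given. By minimality and compactness, there is a finite set $K\ni1$ such that $Kx\times\{1,\ldots,n\}$ meets $U$ for every $x\in X$. Enlarge $K$ to contain all group elements appearing in $\Sigma$. Take a tiling as above, and subdivide the sets $C_i$ so that $1_U$ and all coefficient functions of $\Sigma$ are constant on each \emph{level} $fC_i\times\{j\}$.

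Translations between levels that lie in $U$ and have the same index $i$ are the matrix units of a unital matricial subalgebra $B\subseteq1_UA1_U$. Let $p$ be the sum of the projections onto those levels in $U$ for which $Kf\subseteq F_i$. Then $\Sigma p\subseteq B$. Every idempotent of $B$ is conjugate to the indicator of a clopen set, so conditions (1) and (2) of Definition \ref{defn:am} hold.

For each $i$, at most $|K|\delta|F_i|$ elements $f\in F_i$ fail to satisfy $Kf\subseteq F_i$. So $1_U-p$ covers at most $n|K|\delta|F_i|$ levels with index $i$, while $U$ contains at least $(1-|K|\delta)|F_i|/|K|$ of them. For small $\delta$ the second number is at least $N$ times the first, and condition (3) holds already in $B$.
\end{proof}

\end{document}
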